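# Phase Memory and Phase Collapse in Dilute Binary Mixtures of Bose-Einstein Condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the long-time evolution of the relative phase of two trapped, miscible condensates from the many-body Schrödinger equation in the dilute (Gross-Pitaevskii) limit. The result holds for all but a vanishing fraction of the ways of dividing $N$ atoms between the components. If the excitation energy and the number variance per atom are at most $W\ll N$, the interference signal obeys the Josephson relation over any multiple of the time $(N/W)^{1/2}$, however the energy moves among the modes. For bounded $W$ this proves the Gaussian collapse of the fringes at times of order $N^{1/2}$, with its exact rate.

---

How long two condensates remember their relative phase sets the useful duration of a condensate interferometer. Hall, Matthews, Wieman, and Cornell found that this memory can last beyond 100 ms and outlive the damping of the relative motion [1]. Later experiments reached seconds [2] and identified atom loss as a limiting process [3]. In a lossless gas the phase is expected to advance at the difference of chemical potentials, so that number fluctuations cause a collapse at times of order $N^{1/2}$. This prediction rests on few-mode models [4], Bogoliubov theory [5], or a mean-field ansatz [6], supplemented for excited gases by an ergodic hypothesis [7]. Rigorous derivations of dilute-gas dynamics have error bounds that grow at least exponentially in time [8], unless the gas is released and disperses [9]. To our knowledge none reaches the collapse time in a trap. In this Letter we prove the predicted law on that time scale, without these approximations, and obtain a lower bound on the phase memory of arbitrary weakly excited states.

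We consider $N$ atoms with two internal states, in units $\hbar=2m=1$. With $y=(\mathbf r,\sigma)$ and $y'=(\mathbf r',\tau)$, and with spin sums included in the integrals,

$$H=\int\psi_y^\dagger h\,\psi_y\,dy+\frac12\iint U(y,y')\,\psi_y^\dagger\psi_{y'}^\dagger\psi_{y'}\psi_y\,dy\,dy'.\tag{1}$$

Here $h=-\Delta+V_\sigma$ and $U=N^2v_{\sigma\tau}(N(\mathbf r-\mathbf r'))$. The harmonic traps $V_\sigma\ge0$ may have different centers and frequencies, so the clouds may be largely separated. The potentials $v_{\sigma\tau}=v_{\tau\sigma}\geq0$ are nonzero, smooth, radial, and compactly supported. They need not be weak.

Put $D=-2\Delta+v$. The scattering length $a$ of $v$ is defined by $D(1-w)=0$, with $w=a/|\mathbf r|$ at large distances, so that $\int v(1-w)=8\pi a$. We assume $a_{12}^2\le a_{11}a_{22}$. The number $Q$ of atoms in state 2 is conserved, and $E(n)$ denotes the lowest energy at $Q=n$.

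The only many-body result we import concerns the functional

$$\mathcal E[\phi]=\langle\phi,h\phi\rangle+4\pi\sum_{\sigma\tau}a_{\sigma\tau}\int|\phi_\sigma|^2|\phi_\tau|^2,\qquad\|\phi_1\|^2=1-x,\quad\|\phi_2\|^2=x.\tag{2}$$

For $0<x<1$ it has a unique positive minimizer $\phi$, with energy $e(x)$ and chemical potentials $\mu_\sigma$. If $n/N\to x$, then $E(n)/N\to e(x)$, and states with $Q=n$ and energy $E(n)+o(N)$ have on average only $o(N)$ atoms outside $\phi_1$ and $\phi_2$ [10]. The minimizer is smooth in $x$ [11]. Hence $e'=\mu_2-\mu_1$ and $\kappa\equiv e''(x)=\mathcal H(\partial_x\phi)$, where

$$\mathcal H(\zeta)=2\langle\zeta,(h-\mu)\zeta\rangle+16\pi\sum_{\sigma\tau}a_{\sigma\tau}\int\left(\zeta_\sigma^2\phi_\tau^2+2\zeta_\sigma\zeta_\tau\phi_\sigma\phi_\tau\right).\tag{3}$$

A $\frac\pi2$-pulse of phase $\alpha$ reads out the relative phase. The atom count in a detector of bounded profile $p(\mathbf r)$ then contains the interference term $N\,\mathrm{Re}(e^{-i\alpha}M)$, where

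$$M=\frac1N\int p(\mathbf r)\,\psi_2^\dagger(\mathbf r)\psi_1(\mathbf r)\,d\mathbf r,\qquad M(t)=e^{iHt}Me^{-iHt}.\tag{4}$$

Its full amplitude is $M_0=\int p\,\phi_1\phi_2$.

*Theorem.* There are sets $\mathcal G_N\subset\{0,\dots,N\}$, with $|\mathcal G_N|/N\to1$, for which the following holds. Let $n\in\mathcal G_N$ with $n/N\to x\in(0,1)$, and put $q=Q-n$ and $\omega=E(n+1)-E(n)$. Then

$$N\,[E(n+1)-2E(n)+E(n-1)]\to\kappa.\tag{5}$$

Moreover, let $\Psi$ be any normalized states such that

$$\langle H-E(Q)\rangle+\langle q^2\rangle/N\le W,\qquad 1/N\le W=o(N).\tag{6}$$

Then for every fixed $L$,

$$\sup_{|t|\le L\sqrt{N/W}}\left\|\left[M(t)-Me^{i(\omega+\kappa q/N)t}\right]\Psi\right\|\to0.\tag{7}$$

Mixed states are covered as well [12]. If $\langle q^2\rangle\ll NW$, as for shot noise with $W\gg1$, the term in $\kappa$ drops out and the fringes keep their initial visibility throughout. Suppose instead that $W$ is bounded, that the phase is initially sharp, $(M-M_0)\Psi\to0$, and that $q/\sqrt N$ is asymptotically a centered Gaussian of variance $\nu$. Such states exist [13], and for them Eq. (7) gives

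$$\langle M(t)\rangle=M_0\,e^{i\omega t}\exp\left(-\frac{\kappa^2\nu t^2}{2N}\right)+o(1),\qquad|t|\le L\sqrt N.\tag{8}$$

Equation (5) resolves an energy of order $1/N$. For comparison, the expansion of the ground-state energy in Ref. [14], for one homogeneous component, reaches order $(\ln N)/N$. We avoid such expansions by using double commutators, as in the theory of broken symmetry in finite systems [15]. The new step is to construct a phase operator whose double commutator has exactly the value set by $\kappa$.

In the proof, vectors are sequences indexed by $N$ and contain $N+O(1)$ atoms. The sign $\simeq$ means equality up to $o(1)$. A statement proved for all sequences holds uniformly, since one may choose the worst case at each $N$. We write $\|\Phi\|_*^2=\langle\Phi,(1+H/N)\Phi\rangle$. Vectors, operators, and forms are *energy-bounded* if they are bounded in this norm uniformly in $N$. A bounded $\Phi$ is *condensed* if $(Q/N-x)\Phi\to0$ and its mean number of atoms outside $\phi_1,\phi_2$ is $o(N)$.

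Fix $\eta>0$. The mode conjugate to the phase is $\partial_x\phi$ [5]. We approximate it in the one-body energy norm by a real, smooth, compactly supported $\zeta=(-\chi_1,\chi_2)/2$, with

$$\langle\chi_\sigma,\phi_\sigma\rangle=1,\qquad\mathcal H(\zeta)\le\kappa+\eta.$$

Set $c_\sigma=N^{-1/2}\psi(\chi_\sigma)$, where $\psi(\chi)=\int\chi(y)\psi_y\,dy$. The $c_\sigma$ and $c_\sigma^\dagger$ are bounded and commute up to $O(1/N)$. They are energy-bounded, as one sees by commuting them through the annihilators in Eq. (1) and using $\int U\,dy=O(1/N)$. They preserve condensation, since their commutators with occupation fractions are $O(1/N)$. Splitting $\psi$ into its parts along and orthogonal to $\phi_\sigma$ gives, for condensed $\Phi$,

$$\int\|N^{-1/2}\psi_y\Phi-\phi(y)c_\sigma\Phi\|^2dy\to0,\qquad c_\sigma^\dagger c_\sigma\Phi\simeq\Phi.\tag{9}$$

Define $B=c_2^\dagger c_1$ and $A_0=\frac12B(3-B^\dagger B)$. On condensed vectors $A_0$ is asymptotically unitary and $M\simeq M_0A_0$. The norm of $A_0$ is bounded independently of $\eta$.

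Now let $K=H-F(Q)$ with $F(Q)=Nf_N(Q/N)$. Here the $f_N$ are polynomials of degree at most four, converging to some $f$ with $f'(x)=e'(x)$, and we require $K\ge0$ on $N$-atom states. An $N$-atom vector is *cold* if it is condensed and $\langle K\rangle=o(N)$. We shall construct $A=A_0+O(1/N)$, with $[Q,A]=A$, such that for cold $\Psi$

$$N\langle\Psi,[G,[K,G]]\Psi\rangle\le[\kappa-f''(x)+\eta]\,\|G'\Psi\|^2+o(1).\tag{10}$$

Here $G$ is either of the Hermitian operators $\mathrm{Re}\,A$ and $\mathrm{Im}\,A$, and $G'$ is the other.

We first determine how a cold state behaves when two atoms are close. For real, smooth, compactly supported $m$ and radial $g_{\sigma\tau}=g_{\tau\sigma}$ of the same class, let

$$P[g,m]=N^2\iint g_{\sigma\tau}(N(\mathbf r-\mathbf r'))\,m(y,y')\,\psi_y\psi_{y'}\,dy\,dy'.$$

Only the symmetric part of $m$ near $\mathbf r=\mathbf r'$ matters, so $m=\chi\otimes\phi$ is also allowed. Write $m_{\sigma\tau}(\mathbf r)$ for its diagonal value. For symmetric $m,m'$ the commutation relations give, in operator norm,

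$$[P,c_\sigma^\dagger]=O(1/N),\qquad\frac1N\big[P[g,m],P[g',m']^\dagger\big]\to2\sum_{\sigma\tau}\int g_{\sigma\tau}g'_{\sigma\tau}\int m_{\sigma\tau}m'_{\sigma\tau}.\tag{11}$$

Let $\delta_\epsilon\geq0$ be a smooth radial bump of unit mass and radius $\epsilon$. Write $N^3g(N\mathbf r)=\delta_\epsilon\int g+\operatorname{div}\mathbf Z$ with $\mathbf Z$ radial. By Gauss's law $\mathbf Z$ vanishes beyond radius $\epsilon$, and

$$\|\mathbf Z\|_1\le2\epsilon\|g\|_1,\qquad\|\mathbf Z\|_2^2/N\to\|\nabla\Delta^{-1}g\|_2^2.$$

In the divergence term of $\langle\Xi,P\Phi\rangle$, integrate by parts in $\mathbf r$, move $\psi_{y'}$ onto $\Xi$, and apply the Cauchy-Schwarz inequality in $y$. Any kernel $b$ satisfies

$$\int\|\psi^\dagger(b(y,\cdot))\Xi\|^2dy\le\left(\|b\|_2^2+2N\|b\|_{\rm op}^2\right)\|\Xi\|^2.$$

The divergence term is therefore at most $C_m(\|\mathbf Z\|_2^2/N+\|\mathbf Z\|_1^2)^{1/2}\|\Xi\|\|\Phi\|_*$. The $\delta_\epsilon$ term is a bounded operator to which Eq. (9) applies.

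Taking $\epsilon=1$ gives $\|P\Phi\|\le C\|\Phi\|_*$. Taking $\epsilon\to0$ after $N\to\infty$ gives, for condensed $\Phi$ with $\|\Phi\|_*,\|\Xi\|\le1$,

$$\limsup\Big|\Big\langle\Xi,\Big(P[g,m]-\sum_{\sigma\tau}\bar m_{\sigma\tau}c_\sigma c_\tau\int g_{\sigma\tau}\Big)\Phi\Big\rangle\Big|\le C_m\max_{\sigma\tau}\|\nabla\Delta^{-1}g_{\sigma\tau}\|_2,\tag{12}$$

where $\bar m_{\sigma\tau}=\int m_{\sigma\tau}\phi_\sigma\phi_\tau$.

Next let $\Xi$ be energy-bounded. We discard its spectral part with $H>N^{3/2}$, which has norm $O(N^{-1/4})$, and set $\Theta=P[g,m]^\dagger\Xi/N$. By Eq. (11), $\|\Theta\|=O(N^{-1/2})$. We claim that for every $\Phi$ of finite energy

$$N^{-1}\langle\Phi,H\Theta\rangle=\langle P[Dg,m]\Phi,\Xi\rangle+O(N^{-1/2})\|\Phi\|_*.\tag{13}$$

With $b=g(N(\mathbf r-\mathbf r'))m$ symmetric, we have

$$\frac{PH}{N^2}=\frac{HP}{N^2}+\iint[(h_y+h_{y'}+U)b]\,\psi_y\psi_{y'}+2\iiint b(y,y')U(y,y'')\,\psi_{y''}^\dagger\psi_{y''}\psi_y\psi_{y'}.$$

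The first term contributes at most $N^{-2}\|P\Phi\|\|H\Xi\|$. The second is $P[Dg,m]$ plus a pair operator whose kernel is $O(N)$ and is supported in $|\mathbf r-\mathbf r'|\le C/N$. That kernel has $L^2$ norm $O(N^{-1/2})$, while Hardy's inequality bounds $\iint\|\psi_y\psi_{y'}\Phi\|^2$ over its support by $C\|\Phi\|_*^2$. In the third term $\|\psi(b(y,\cdot))\|=O(1/N)$, and Cauchy-Schwarz with weight $U$ bounds the other factors by $C\sqrt N\|\Phi\|_*\|\Xi\|$. This proves Eq. (13). The choice $\Phi=\Theta$ shows that $\Theta$ is energy-bounded.

Cut off $w$ smoothly at a large radius $R$ to obtain $w_R$, and put $u_R=v-Dw_R$. Then $\int u_R=8\pi a$. By scaling, $\|\nabla\Delta^{-1}u_R\|_2=O(R^{-1/2})$ and $\int w_Ru_R=O(1/R)$.

For cold $\Psi$, positivity of $K$ and Cauchy-Schwarz give $\langle\Psi,K\Theta\rangle=o(N)$. The same holds with $H$ in place of $K$, because $\|\Theta\|\to0$. Equation (13) then yields $\langle\Xi,P[Dw_R,m]\Psi\rangle\to0$. Applying Eq. (12) to $u_R$ and letting $R\to\infty$, we obtain

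$$\langle\Xi,P[v,m]\Psi\rangle\simeq\sum_{\sigma\tau}8\pi a_{\sigma\tau}\bar m_{\sigma\tau}\langle\Xi,c_\sigma c_\tau\Psi\rangle.\tag{14}$$

By Eq. (11) this remains true if $\Psi$ is multiplied by a polynomial in the $c_\sigma,c_\sigma^\dagger$.

We can now evaluate the double commutator of $G_0=\mathrm{Re}\,A_0$ or $\mathrm{Im}\,A_0$. The elementary commutators are

$$\begin{aligned}
\sqrt N\,[c_\sigma,H]&=\psi(h\chi_\sigma)+\iint U\chi_\sigma(y)\,\psi_{y'}^\dagger\psi_{y'}\psi_y,\\
N[c_\tau,[c_\sigma,H]]&=P[v,\chi_\sigma\otimes\chi_\tau],\\
N[[c_\sigma,H],c_\tau^\dagger]&=\langle\chi_\sigma,h\chi_\tau\rangle+\iint U\chi_\sigma(y)\,\psi_{y'}^\dagger\,[\chi_\tau(y)\psi_{y'}+\chi_\tau(y')\psi_y],
\end{aligned}\tag{15}$$

where $\chi_\sigma$ vanishes on the other spin state. The last line is a bounded operator. In the first, Cauchy-Schwarz with weight $U$ gives

$$|\langle\Phi,[c_\sigma,H]\Phi'\rangle|\le C\|\Phi\|\|\Phi'\|_*.\tag{16}$$

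For condensed $\Phi$ and energy-bounded $\Phi'$, the same estimate and Eq. (9) give

$$\langle\Phi,[c_\sigma,H]\Phi'\rangle\simeq N^{-1/2}\langle\Phi,\psi(h\chi_\sigma)\Phi'\rangle+\sum_\tau\langle c_\tau\Phi,P[v,\chi_\sigma\otimes\phi_\tau]\Phi'\rangle.\tag{17}$$

Also $[c_1,F]=0$ and $[c_2,F]=[F(Q+1)-F(Q)]c_2$. By the Leibniz rule, $Y=[K,G_0]$ and $N[G_0,Y]$ are thus energy-bounded forms.

Since $G_0$ conserves the total atom number, we may subtract $\mu_1$ times that number from $K$ when expanding $N[G_0,Y]$. In a cold state, terms containing a single commutator $[c_\sigma,K]$ or its adjoint then vanish. This follows from Eqs. (14) and (17), $f'(x)=\mu_2-\mu_1$, and the Euler-Lagrange equation of Eq. (2).

In the remaining terms, the double commutators multiply first derivatives of $G_0$, regarded as a function of commuting variables $z_\sigma$. By Eq. (9) these derivatives are evaluated at $|z_\sigma|=1$, where

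$$dG_0=\gamma\sum_\sigma(-1)^\sigma\,\mathrm{Im}(\bar z_\sigma\,dz_\sigma).$$

Here $\gamma=\mathrm{Im}\,A_0$ for $G_0=\mathrm{Re}\,A_0$, and $\gamma=-\mathrm{Re}\,A_0$ otherwise. The remaining terms thus sum to

$$\frac{N\gamma^2}{2}\sum_{\sigma\tau}(-1)^{\sigma+\tau}\,\mathrm{Re}\left(\bar z_\sigma\bar z_\tau[c_\tau,[c_\sigma,K]]+\bar z_\sigma z_\tau[[c_\sigma,K],c_\tau^\dagger]\right).$$

We evaluate these with Eqs. (9), (14), and (15), writing $\hat v=\int v$:

$$\begin{aligned}
N\langle\Psi,[G_0,Y]\Psi\rangle&\simeq\|\gamma\Psi\|^2\Big\{2\langle\zeta,(h-\mu)\zeta\rangle-f''(x)\\
&\qquad+2\sum_{\sigma\tau}\int\left[\hat v_{\sigma\tau}\zeta_\sigma^2\phi_\tau^2+(\hat v_{\sigma\tau}+8\pi a_{\sigma\tau})\zeta_\sigma\zeta_\tau\phi_\sigma\phi_\tau\right]\Big\}\\
&=\|\gamma\Psi\|^2\,\{\mathcal H(\zeta)-f''(x)+\mathcal B\}.
\end{aligned}\tag{18}$$

The excess over the desired value is

$$\mathcal B=\sum_{\sigma\tau}\int v_{\sigma\tau}w_{\sigma\tau}\int m_{\sigma\tau}^2,\qquad m=\zeta\otimes\phi+\phi\otimes\zeta.$$

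It arises because $A_0$ transfers an atom without adjusting the pair correlations.

To remove this excess, put $k=K/N$ and $\Pi=(1+k)^{-1}$, and define

$$A=A_0+\frac1N\left(\Pi^2[K,A_0]\Pi-\Pi[K,A_0]\Pi^2\right).\tag{19}$$

Then $G=G_0+G_1/N$ with $G_1=\Pi^2Y\Pi-\Pi Y\Pi^2$. On $N$-atom states $\langle1+k\rangle$ is equivalent to $\|\cdot\|_*^2$, so $\Pi$ maps the dual of the energy space boundedly into that space. Furthermore $N[G_0,\Pi]=\Pi Y\Pi$. It follows that $G_1$ and $N[G_0,G_1]$ are bounded and energy-bounded, and that $[K,G]$ is an energy-bounded form.

The same bounds hold for the mixed commutators of real and imaginary parts, so $N[A^\dagger,A]\simeq N[A_0^\dagger,A_0]$. The latter vanishes on condensed vectors. Its leading symbol is the Poisson bracket of $\bar A_0$ and $A_0$, whose differentials are proportional at $|z_\sigma|=1$.

The Jacobi identity gives

$$N[G,[K,G]]=N[G_0,Y]+2[G_1,Y]+[k,N[G_0,G_1]]+2G_1kG_1-G_1^2k-kG_1^2.$$

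In a cold state, every term with $k$ at an end vanishes by Cauchy-Schwarz. Also $\|\Pi\Psi-\Psi\|_*\to0$. With $\xi=\Pi Y\Psi$, we therefore have $G_1\Psi\simeq-(1-\Pi)\xi$ in the energy norm. Since $Y$ is anti-Hermitian, $\langle[G_1,Y]\rangle\simeq-2\langle\xi,k\xi\rangle$, while $\langle G_1kG_1\rangle\le\langle\xi,k\xi\rangle+o(1)$. Thus

$$N\langle[G,[K,G]]\rangle\le N\langle[G_0,Y]\rangle-2\langle\xi,k\xi\rangle+o(1).\tag{20}$$

For energy-bounded $\Theta$ with $\|\Theta\|\to0$, positivity of $k$ and the identity $k\xi=Y\Psi-\xi$ imply

$$\langle\xi,k\xi\rangle\ge2\,\mathrm{Re}\langle\Theta,Y\Psi\rangle-\langle\Theta,k\Theta\rangle-o(1).\tag{21}$$

Expand $Y$ again by the Leibniz rule. Bounded terms do not contribute to $\langle\Theta,Y\Psi\rangle$, and by Eq. (16) neither do those containing $[H,c_\sigma]$. Those containing $[H,c_\sigma^\dagger]$ follow from the adjoint of Eq. (17), with $\partial G_0/\partial\bar z_\sigma=\frac i2(-1)^\sigma\gamma z_\sigma$:

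$$\langle\Theta,Y\Psi\rangle\simeq\frac12\sum_j\langle P[v,m^j]\Theta,\Xi_j\rangle,\qquad\Xi_j=i\gamma c_\sigma c_\tau\Psi.$$

Here $j=\{\sigma,\tau\}$ runs over the three unordered spin pairs, and $m^j$ is the corresponding part of $m$.

Choose $\Theta=(2N)^{-1}\sum_jP[w_R,m^j]^\dagger\Xi_j$, with each $\Xi_j$ truncated as before. Equations (11) and (13) give

$$\langle\Theta,Y\Psi\rangle\simeq\tfrac12\mathcal B\|\gamma\Psi\|^2,\qquad\langle\Theta,k\Theta\rangle\simeq\tfrac12[\mathcal B+O(1/R)]\|\gamma\Psi\|^2.$$

Letting $R\to\infty$ in Eq. (21), we find $2\langle\xi,k\xi\rangle\ge\mathcal B\|\gamma\Psi\|^2-o(1)$. This cancels the excess in Eqs. (18) and (20), and Eq. (10) is proved.

We turn to the ground-state energies, writing $\partial^2$ for the second difference. Let $n/N\to x$, with no other condition on $n$. Take $f(s)=e(x)+e'(x)(s-x)-\Lambda(s-x)^2$, with $\Lambda$ so large that $f\le e$ on an interval around $x$ and $f<0$ outside it. Subtracting a constant $o(1)$ from $f$ makes $K\ge0$, and the ground state $\Psi$ at $Q=n$ is cold.

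Use $A\Psi$ and $A^\dagger\Psi$ as trial states at $n\pm1$:

$$\partial^2(E-F)(n)\le\frac{\langle A^\dagger[K,A]\rangle}{\|A\Psi\|^2}+\frac{\langle A[K,A^\dagger]\rangle}{\|A^\dagger\Psi\|^2}.$$

The numerators are bounded, and their sum is $\sum_G\langle[G,[K,G]]\rangle$. The denominators tend to one and differ by $o(1/N)$. Since $\sum_G\|G\Psi\|^2\to1$ and $\eta$ is arbitrary, Eq. (10) gives

$$\limsup N\partial^2E(n)\le e''(x).\tag{22}$$

Because $E/N$ converges to $e$, this bound must be saturated for most $n$. We show this by counting contact points, as in the Alexandrov-Bakelman-Pucci method [16]. Put $\rho(n)=E(n)-Ne(n/N)$. If $\delta=\delta_N\to0$ slowly enough, then on $\delta N\le n\le(1-\delta)N$ we have

$$|\rho|\le\delta^4N,\qquad\partial^2\rho\le\delta^2/N.$$

Let $S(n)=\rho(n)+\delta n^2/2N$. Define $\mathcal G_N$ as the set of points in this range that minimize $S(n)-\delta sn$ for some $s\in[2\delta,1-2\delta]$.

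Each minimizer satisfies $|n-sN|\le2\delta^{3/2}N+1$ and so is interior. It can serve only an interval of slopes $\delta s$ of length at most $\partial^2S\le(\delta+\delta^2)/N$. Therefore

$$|\mathcal G_N|\ge N(1-4\delta)/(1+\delta).$$

At such a point, summing the bound on $\partial^2S$ twice gives $0\le S(n+q)-S(n)-\delta sq\le2\delta q^2/N$.

From now on $n\in\mathcal G_N$ and $n/N\to x$. Taylor expansion of $e$ yields

$$E(n+q)=E(n)+\lambda q+\left[\kappa+o(1)+O(|q|/N)\right]\frac{q^2}{2N},\qquad\lambda\to e'(x),\tag{23}$$

uniformly for $|q|\le\frac12N\min(x,1-x)$. The cases $q=\pm1$ prove Eq. (5) and give $\omega=\lambda+[\kappa+o(1)]/2N$.

For the dynamics, take $\eta\le\frac12$ and

$$F(n+q)=E(n)+\lambda q+(\kappa-2\eta)\frac{q^2}{2N}-\Lambda\frac{q^4}{N^3}.\tag{24}$$

For large $\Lambda=\Lambda(\eta)$ we have $E-F\ge\eta q^2/2N$. This follows from Eq. (23) within its range and from $E\ge0$ outside it. Hence

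$$K\ge H-E(Q)+\eta q^2/2N.$$

Decomposing into sectors of $Q$ and using Ref. [10], we see that every bounded vector with $\langle K\rangle=o(N)$ is cold.

Suppose $\|\Phi\|\le1$ and $\langle\Phi,K\Phi\rangle\le W$, and consider

$$J(s)=\langle e^{isG}\Phi,Ke^{isG}\Phi\rangle\ge0,\qquad|s|\le s_0=\sqrt{NW/\eta}.$$

Since $|J'|\le C_\eta(1+J/N)$ and $s_0=o(N)$, these vectors stay cold. Equation (10) then gives $J''\le4\eta/N$ for large $N$. As in Glaeser's inequality [17], positivity limits the slope:

$$0\le J(\pm s_0)\le3W\pm s_0J'(0).$$

Thus $|J'(0)|\le3\sqrt{\eta W/N}$, and $J\le6W$ throughout the interval.

Put $\|\Phi\|_W^2=\|\Phi\|^2+\langle\Phi,K\Phi\rangle/W$. The form $i[K,G]$ is Hermitian, so the bound on its diagonal values $J'(0)$ implies

$$|\langle\Phi',[K,G]\Phi\rangle|\le3\sqrt{\eta W/N}\,\|\Phi'\|_W\|\Phi\|_W.$$

The evolution $e^{-iKt}$ preserves this norm. With $A_t=e^{iKt}Ae^{-iKt}$ and $|t|\le L\sqrt{N/W}$, integration in time gives

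$$|\langle\Phi',(A_t-A)\Phi\rangle|\le6L\sqrt\eta\,\|\Phi'\|_W\|\Phi\|_W.\tag{25}$$

To turn this into a norm estimate, take $\Phi$ as above and

$$\Phi'=\epsilon^{-1}\left[\sin(\epsilon\,\mathrm{Re}\,A)+i\sin(\epsilon\,\mathrm{Im}\,A)\right]\Phi,\qquad\epsilon=\eta^{1/6}\le s_0.$$

Then $\|\Phi'-A\Phi\|\le C\epsilon^2$, and $J\le6W$ gives $\|\Phi'\|_W\le C/\epsilon$. Both constants are independent of $\eta$. Condensation of $\Phi$ and $e^{-iKt}\Phi$ gives $\|A_t\Phi\|\simeq\|A\Phi\|$. Consequently

$$\|(A_t-A)\Phi\|^2\simeq-2\,\mathrm{Re}\langle A\Phi,(A_t-A)\Phi\rangle\le C(1+L)\eta^{1/3}.\tag{26}$$

Finally, let $\Psi$ satisfy Eq. (6). We discard its part with $|q|>(N^3W)^{1/4}$, whose norm is at most $(W/N)^{1/4}$. On the remainder $|q|=o(N)$, so $E-F\le q^2/N$ and $\langle K\rangle\le W$.

With $\Omega=F(Q+1)-F(Q)$ we have exactly $e^{iHt}Ae^{-iHt}=A_te^{i\Omega t}$. On the same range of $q$,

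$$|\Omega-\omega-\kappa q/N|\le3\eta(|q|+1)/N.$$

Replacing $\Omega$ by $\omega+\kappa q/N$ therefore changes $e^{i\Omega t}\Psi$ by at most $6L\eta$ in norm. Apply Eq. (26) to $\Phi=e^{i\Omega t}\Psi$, and use $M\simeq M_0A$ on the condensed vectors $\Phi$ and $e^{-iHt}\Psi$. The upper limit of the left side of Eq. (7) is then at most $C[(1+L)^{1/2}\eta^{1/6}+L\eta]$. Letting $\eta\to0$ completes the proof.

The argument uses the motion of the clouds only through conservation of energy and atom numbers. Energy may pass from a collective oscillation into any number of internal modes without disturbing the phase on these time scales. For weak excitation, this establishes the robustness suggested in Ref. [1].

The theorem has definite limits. It supplies no rate of convergence and does not identify the exceptional populations. It omits atom loss and technical noise. It does not cover the violent initial separation in Ref. [1], where the excitation energy per atom is not small. Miscibility enters only through the static facts of Refs. [10,11], but the $^{87}$Rb pair of Ref. [1] lies marginally outside that condition [18], so those facts would have to be checked for it separately.

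We have derived the Josephson relation for a trapped dilute mixture on times of order $(N/W)^{1/2}$, together with the Gaussian collapse of its interference fringes. The collapse rate is the curvature of the Gross-Pitaevskii energy and depends on the interactions only through the scattering lengths. A quantitative version of Eq. (10) could remove the exceptional populations and give error bounds at experimental atom numbers.

---

[1] D. S. Hall, M. R. Matthews, C. E. Wieman, and E. A. Cornell, Phys. Rev. Lett. **81**, 1543 (1998).

[2] M. Egorov *et al.*, Phys. Rev. A **84**, 021605(R) (2011).

[3] Y. Li *et al.*, Phys. Rev. Lett. **125**, 123402 (2020).

[4] E. M. Wright, D. F. Walls, and J. C. Garrison, Phys. Rev. Lett. **77**, 2158 (1996); Y. Castin and J. Dalibard, Phys. Rev. A **55**, 4330 (1997); J. Javanainen and M. Wilkens, Phys. Rev. Lett. **78**, 4675 (1997).

[5] M. Lewenstein and L. You, Phys. Rev. Lett. **77**, 3489 (1996); A. S. Sørensen, e-print cond-mat/0110372.

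[6] A. Sinatra and Y. Castin, Eur. Phys. J. D **8**, 319 (2000). The form of Eq. (8) is the prediction of Refs. [4–6].

[7] A. Sinatra, Y. Castin, and E. Witkowska, Phys. Rev. A **75**, 033616 (2007); Y. Castin and A. Sinatra, C. R. Physique **19**, 316 (2018).

[8] L. Erdős, B. Schlein, and H.-T. Yau, Ann. Math. **172**, 291 (2010), for fixed times. For error bounds see N. Benedikter, G. de Oliveira, and B. Schlein, arXiv:1208.0373; C. Brennecke and B. Schlein, arXiv:1702.05625; C. Caraci, J. Oldenburg, and B. Schlein, arXiv:2308.11687. The use of pair operators built from the scattering solution comes from this literature.

[9] J. Chong, J. Lee, and Z. Sun, arXiv:2501.18787.

[10] A. Michelangeli, P. T. Nam, and A. Olgiati, arXiv:1803.05413, Theorem 2.1.

[11] Equation (3) is twice the quadratic form of $h-\mu_\sigma+8\pi\sum_\tau a_{\sigma\tau}\phi_\tau^2$, plus $32\pi\sum a_{\sigma\tau}\int\zeta_\sigma\phi_\sigma\zeta_\tau\phi_\tau$. The operator has the positive function $\phi_\sigma$ as its isolated zero-energy ground state. The added term is nonnegative by miscibility. Thus $\mathcal H$ is coercive on $\zeta_\sigma\perp\phi_\sigma$, and the implicit function theorem gives a smooth branch of solutions. This branch consists of the minimizers, which are continuous in $x$ by compactness and uniqueness. Elliptic regularity makes $\phi$ smooth in $\mathbf r$. The decomposition also shows that $\kappa>0$ unless both $\phi_1\propto\phi_2$ and $a_{12}^2=a_{11}a_{22}$.

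[12] For a mixture, Eq. (7) is understood in mean square. Pure components for which the left side of Eq. (6) exceeds $\ell W$ have total weight at most $1/\ell$. Apply the theorem uniformly to the others, and let $\ell\to\infty$.

[13] Use Eq. (24) with $\eta=\frac12$, so that the operator averaged in Eq. (6) is at most $4K$. The ground state $\Psi_n$ has $K\Psi_n=0$. By Eq. (15), $\langle B^j\Psi_n,KB^j\Psi_n\rangle\le\langle[B^{\dagger j},[K,B^j]]\rangle=O(1/N)$ for fixed $j$. If $\ell\to\infty$ slowly, $\Phi=\ell^{-1/2}\sum_{j=0}^{\ell-1}B^j\Psi_n$ therefore has $\|\Phi\|\to1$, $\langle K\rangle\to0$, and $B\Phi\simeq\Phi$. Let $\Phi_s=e^{is\,\mathrm{Im}B}\Phi$ with $|s|\le N^{2/3}$. Since $[B,B^\dagger]=O(1/N)$, we still have $B\Phi_s\simeq\Phi_s$. Since $i[Q,\mathrm{Im}B]=\mathrm{Re}B$, we have $\|(q-s)\Phi_s\|=O(\ell)+o(|s|)$. Positivity of $K$ and the $O(1/N)$ bound on double commutators give $\langle\Phi_s,K\Phi_s\rangle\le C(1+s^2/N)$. The normalized mixture of the $\Phi_s$, with Gaussian weight of variance $\nu N$, has the required properties.

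[14] C. Caraci, A. Olgiati, D. Saint Aubin, and B. Schlein, arXiv:2311.07433.

[15] P. Horsch and W. von der Linden, Z. Phys. B **72**, 181 (1988); T. Koma and H. Tasaki, J. Stat. Phys. **76**, 745 (1994).

[16] L. A. Caffarelli and X. Cabré, *Fully Nonlinear Elliptic Equations* (American Mathematical Society, Providence, 1995), Chap. 3.

[17] G. Glaeser, Ann. Inst. Fourier **13**, 203 (1963).

[18] M. Egorov *et al.*, Phys. Rev. A **87**, 053614 (2013).
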